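\documentclass[onecolumn,amssymb,amsmath,aps,prl,10pt]{revtex4}
\newcommand{\cN}{{\cal N}}\newcommand{\cK}{{\cal K}}\newcommand{\cD}{{\cal D}}
\newcommand{\cL}{{\cal L}}\newcommand{\cE}{{\cal E}}\newcommand{\cF}{{\cal F}}
\newcommand{\cZ}{{\cal Z}}\newcommand{\cU}{{\cal U}}\newcommand{\cA}{{\cal A}}
\newcommand{\ph}{\varphi}\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\re}{{\rm Re}\,}\newcommand{\im}{{\rm Im}\,}\newcommand{\Op}{{\rm Op}}
\newcommand{\dd}{\mathfrak d}\newcommand{\bP}{{\mathbb P}}
\newcommand{\be}{\begin{equation}}\newcommand{\ee}{\end{equation}}
\begin{document}

\title{Breakdown of the Gross-Pitaevskii Equation and\\
Rigorous Derivation of the Truncated Wigner Approximation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study how long a stationary Bose-Einstein condensate survives under the many-body
Schr\"odinger dynamics in the Gross-Pitaevskii limit, and what replaces it. If the linearized
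equation has no exponentially growing mode, the condensate persists for a time polynomial in the
particle number $N$. If it has growth rate $\lambda>0$, complete condensation is lost at a time
$T_N\sim(\log N)/2\lambda$, which we locate up to $O(1)$. Throughout the breakdown, the marginal
densities are averages over solutions of the nonlinear equation, with initial data sampled from the
quantum fluctuations.
\end{abstract}

\maketitle

Dilute Bose gases can be prepared in excited states and observed as they decay. Dark solitons break
up into vortex rings, and colliding condensates scatter into a halo \cite{exp}. The standard
description of a condensate of $N$ atoms with scattering length $a_0/N$ is the Gross-Pitaevskii (GP)
equation
\be\label{GP}
i\partial_t u=g(u):=\big(-\Delta+V_{\rm ext}-\mu+8\pi a_0|u|^2\big)u .
\ee
According to \eqref{GP}, a perfectly prepared stationary state never decays, however unstable it is.

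It has long been predicted that quantum fluctuations invalidate this conclusion after a time of
order $\log N$ \cite{CD}. To compute what happens next, physicists use the \emph{truncated Wigner
approximation} \cite{TWA}: they add noise of size $N^{-1/2}$, distributed according to the Wigner
function, to the initial datum, solve \eqref{GP}, and average. The true range of validity of the GP
theory, and the correctness of this prescription, are questions about the many-body dynamics on a
time scale that diverges with $N$.

Erd\H os, Schlein and Yau derived \eqref{GP} for fixed times \cite{ESY}. Later work gave other
proofs, optimal rates in $N$, and norm approximations \cite{P,BOS,BS,BK,COS}. The error bounds in
these papers grow with time at rates that are not identified. Better long time bounds are known for
weaker interactions \cite{long}, and they describe situations in which the condensate survives.
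Logarithmic time scales are familiar from semiclassical analysis with finitely many degrees of
freedom \cite{Eh}, and from the mean-field limit of classical particles \cite{HN}. To our knowledge,
neither the dynamical loss of condensation nor the truncated Wigner approximation has been derived
in the GP limit. In this letter we prove both, for every unstable stationary solution on the torus
and for interactions of arbitrary strength.

\smallskip

We work on the bosonic Fock space $\cF$ over the three dimensional unit torus, with fields $a_x$ and
number operator $\hat N$. The subspace with at most $n$ particles is $\cF_n$. The Hamiltonian is
\[
H=\int a_x^*(-\Delta+V_{\rm ext}-\mu)a_x+\frac12\iint V_N(x-y)\,a_x^*a_y^*a_ya_x ,\qquad V_N(x)=N^2V(Nx).
\]
Here $V\ge0$ is bounded, radial and compactly supported, with scattering length $a_0>0$, and
$V_{\rm ext}$ is smooth and real. The constant $\mu$ only produces a phase in each particle sector.
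The marginal density $\gamma^{(k)}_{N,t}$ of $\Psi_t=e^{-itH}\Psi$ has the kernel
$N^{-k}\la\Psi_t,a^*_{y_1}\cdots a^*_{y_k}a_{x_k}\cdots a_{x_1}\Psi_t\ra$. Equation \eqref{GP}
conserves
\[
\cE(u)=\int|\nabla u|^2+(V_{\rm ext}-\mu)|u|^2+4\pi a_0|u|^4 .
\]
The fluctuations around a reference function $u$ are described by
\[
c_x=a_x-\sqrt N u(x),\qquad \cN=\int c_x^*c_x,\qquad Z_w=i\big(c^*(w)-c(w)\big)=2\,\im\la w,c\ra .
\]

Let $\ph$ be a smooth solution of $g(\ph)=0$ with $\|\ph\|_2=1$. We consider normalized initial
states $\Psi=\Psi_N$ such that, with $u=\ph$,
\be\label{data}
\Psi\in\cF_{2N},\qquad \la\Psi,\cN\Psi\ra\le C,\qquad \la\Psi,H\Psi\ra\le N\cE(\ph)+C .
\ee
These are condensates with bounded depletion and bounded excess energy. Examples are constructed
after Theorem 2.

The linearization of \eqref{GP} at $\ph$ is the real-linear operator $J=-ig'(\ph)$. Its flow
$S(t)=e^{tJ}$ preserves the symplectic form $\im\la\cdot,\cdot\ra$. We show below that $J$ has
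finitely many eigenvalues off the imaginary axis. Let $\lambda\ge0$ be the largest real part of an
eigenvalue.

If $\lambda>0$, let $\cU$ be the real span of the generalized eigenspaces with real part $\lambda$,
and let $r+1$ be the size of the largest Jordan block in $\cU$. Define $T_N$ by
\[
\sigma(T_N)=\sqrt N,\qquad \sigma(t)=(1+t)^re^{\lambda t}.
\]
The coordinates of the spectral projection of $c$ onto $\cU$ are operators $Z_w$, with $w$ in the
generalized eigenspaces of real part $-\lambda$. The symplectic form vanishes there, so these
operators commute. Their joint distribution in $\Psi$ is a probability measure $\nu_N$ on $\cU$, the
marginal of the Wigner function. For $\xi\in\cU$, let $u^\xi_t$ solve \eqref{GP} with
\[
u_0^\xi=\ph+N^{-1/2}\xi .
\]
We write $P_u$ for the orthogonal projection onto $u$.

\smallskip

{\bf Theorem 1.} {\it Assume \eqref{data}.

(a) If $\lambda=0$, there is $\beta_0>0$ such that $\gamma^{(1)}_{N,t}\to P_\ph$ in trace norm,
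uniformly for $0\le t\le N^{\beta_0}$.

(b) If $\lambda>0$, then for every $k\ge1$ and $K'>0$,
\be\label{main}
\lim_{N\to\infty}\ \sup_{0\le t\le T_N+K'}{\rm Tr}\,\Big|\gamma^{(k)}_{N,t}-\int_{\cU}P_{u^\xi_t}^{\otimes k}\,d\nu_N(\xi)\Big|=0 .
\ee

(c) If $\lambda>0$, then $T_N$ is the lifetime of the condensate. We have
$\gamma^{(1)}_{N,t_N}\to P_\ph$ whenever $t_N\ge0$ and $T_N-t_N\to\infty$. For every fixed
$\tau\in\mathbb R$, on the other hand, the largest eigenvalue of $\gamma^{(1)}_{N,T_N+\tau}$ stays
bounded away from one.}

\smallskip

At time $T_N$ the solutions $u^\xi$ are at distance of order one from $\ph$, so \eqref{main} is a
fully nonlinear statement. No randomness is put into the model, and $\Psi_t$ remains a pure state.
By (c), no single orbital describes it at time $T_N$.

The unstable case occurs already for $V_{\rm ext}=0$. For small $b=8\pi a_0$, the implicit function
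theorem gives a real stationary solution
\[
\ph=\sqrt2\sin(2\pi x_1)+O(b),\qquad \mu=4\pi^2+\tfrac32b+O(b^2),
\]
odd in $x_1$ and independent of $x_2,x_3$. It represents two counterpropagating condensates. On real
and imaginary parts, $J(v_1,v_2)=(L_-v_2,-L_+v_1)$ with $L_\pm=-\Delta-\mu+(2\pm1)b\ph^2$. On
functions $v(x_1)\cos(2\pi x_2)$, the lowest eigenvalues of $L_+$ and $L_-$ are $3b/2+O(b^2)$ and
$-b/2+O(b^2)$. So $L_+^{1/2}L_-L_+^{1/2}$ has a negative eigenvalue there, and $\lambda>0$ (compare
\cite{RT}). Hence the GP approximation cannot hold uniformly in time on the torus.

\smallskip

{\it Outline of the proof.} In part (i) we attach to each solution of the linearized equation a
many-body observable which is conserved up to a quadratic error. This identifies the exact growth
rate. The correlation kernel comes from \cite{BOS}. Completing the square with renormalized fields
is an idea of \cite{Br,BK}, and the relative energy method goes back to \cite{P,BS}.

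A bound on the expected depletion cannot by itself reach $T_N$, because rare large fluctuations may
dominate the expectation. In part (ii) we therefore follow probabilities, and localize the state
after each unit of time. This leads up to $T_N-K$. In part (iii) the fluctuations are macroscopic
and become classical random variables, as in the theory of Wigner measures \cite{AN}. We prove that
they stay near solutions of \eqref{GP} with probability tending to one. Part (iv) combines the two
regimes.

Constants do not depend on $N$. All reference functions $u$ are bounded in $H^7$ by a constant $C_0$.
For a test function, $\|w\|$ is the $C^2$ norm, plus $\|\dot w\|_\infty$ if $w$ depends on time.

\smallskip

{\it (i) Almost conserved observables.} Let $(-2\Delta+V)f=0$ with $f\to1$ at infinity. Then
$\int Vf=8\pi a_0$, and $1-f=a_0/|x|$ outside the support of $V$. Take a smooth radial cutoff
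$\chi$, supported in $|x|<\ell<1/2$ and equal to one near the origin. Put
$\omega(x)=(1-f(Nx))\chi(x)$ and $f_N=1-\omega$. For large $N$,
\be\label{scat}
-2\Delta\omega=V_Nf_N-U/N,\qquad N|\omega|\le C|x|^{-1},\qquad N|\nabla\omega|\le C|x|^{-2},
\ee
where $U$ is smooth and independent of $N$. With $\alpha=\sqrt Nu$, define the kernels
\[
k=-\omega(x-y)\alpha(x)\alpha(y),\qquad \kappa=-\nabla\omega(x-y)\alpha(x)\alpha(y).
\]
We fix $\ell$, depending on $C_0$, so that $\|k\|_{\rm HS}\le1/4$. Note that
$\|\kappa\|_{\rm op}\le C$ and $\|\kappa\|_{\rm HS}\le C\sqrt N$. Writing
$(kc^*)_x=\int k(x,y)c_y^*dy$, set
\[
B_x=\nabla c_x-(\kappa c^*)_x,\qquad
D_{xy}=a_xa_y-f_N\alpha(x)\alpha(y)=c_xc_y-k(x,y)+\alpha(x)c_y+\alpha(y)c_x .
\]
We collect these into $X=(B,\sqrt{V_N/2}\,D)$. Norms such as $\|X\Phi\|$ include the integration
over $x$ and $y$. Let
\[
\cK=X^*X,\qquad \cD=\cK+\cN+1,\qquad \|\Phi\|_+^2=\la\Phi,(\cD+\cN^2/N)\Phi\ra .
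\]
Since $\cN^2=\int c_x^*\cN c_x+\cN$ and $\cN\le2\hat N+CN$, we have
$\|\Phi\|_+^2\le C\la\Phi,\cD\Phi\ra$ on $\cF_{3N}$.

We call a polynomial of degree at most two in $c,c^*$ \emph{tame} if the following are $O(1)$: its
constant term, the $L^2$ norm of its linear part, the operator norm of its $c^*c$ kernel, and the
Hilbert-Schmidt norm of its $c^*c^*$ and $cc$ kernels. A self-adjoint tame polynomial lies between
$\pm C(\cN+1)$.

Finally, let $k'=-\omega(x-y)\big(w(x)\alpha(y)+\alpha(x)w(y)\big)$ be the variation of $k$ when
$\alpha$ varies by $w$, and set
\[
G_w=Z_w+Y_w,\qquad Y_w=\frac i2\iint k'c_x^*c_y^*+{\rm h.c.}
\]
By \eqref{scat}, $\sup_x\|k'(x,\cdot)\|_2\le CN^{-1/2}\|w\|$. In particular
$\pm Y_w\le CN^{-1/2}\|w\|(\cN+1)$.

\smallskip

{\bf Theorem 2.} {\it There is a tame polynomial $Q$ such that
\be\label{exp}
H=N\cE(u)+\sqrt N\,Z_{-ig(u)}+\cK+Q .
\ee
If $u$ solves \eqref{GP} and $w$ is smooth, then
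\be\label{var}
i[H,G_w]+\partial_tG_w=Z_{\dot w+ig'(u)w}+R,\qquad
|\la\Phi,R\Phi'\ra|\le CN^{-1/2}\|w\|\,\|\Phi\|_+\|\Phi'\|_+ .
\ee}

{\it Proof.} Write $\varrho=|\alpha|^2$. Inserting $a_xa_y=D+f_N\alpha\alpha$, the interaction
becomes
\[
\frac12\iint V_ND^*D+\re\iint V_Nf_N\bar\alpha\bar\alpha\,cc
+2\re\la(V_Nf_N*\varrho)\alpha,c\ra+\frac12\iint V_N(f_N^2+2f_N\omega)\varrho\varrho .
\]
Integration by parts and \eqref{scat} give
\[
\int B^*B=\int\nabla c^*\nabla c+\re\iint V_Nf_N\alpha\alpha\,c^*c^*+\|\kappa\|_{\rm HS}^2+\text{tame}.
\]
The tame part consists of a $c^*c$ term with a bounded kernel, the pair kernel $Uuu$, and the pair
kernel $N\nabla\omega(x-y)\cdot\nabla u(x)u(y)$. The last one is $O(|x-y|^{-1})$ after
symmetrization, because $\nabla\omega$ is odd.

From $|\nabla\omega|^2=\frac12\Delta\omega^2-\omega\Delta\omega$ we get
$\|\kappa\|_{\rm HS}^2=\frac12\iint V_Nf_N\omega\varrho\varrho+O(1)$. The constants therefore add up
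to $\frac12\iint V_Nf_N\varrho\varrho+O(1)$. Since
$V_Nf_N*\varrho=8\pi a_0|u|^2+O(N^{-2})$, this proves \eqref{exp}. The coefficients of $Q$ are
polynomials in $u,\bar u$, and the same estimates bound their derivatives with respect to
$u\in C^2$.

Let $\dd$ be the sum of two derivations: $i[G_w,\cdot\,]$, and the derivative with respect to $u$ in
the direction $N^{-1/2}w$ at fixed $a$. Since $i[G_w,a]=w+k'c^*$, we have $\dd\alpha=w$ and
$\dd c=k'c^*$. The Hamiltonian does not depend on $u$. Applying $\dd$ to \eqref{exp} thus yields
\[
i[G_w,H]=2\sqrt N\re\la g(u),w+k'c^*\ra+2\re\la g'(u)w,c\ra+\dd\cK+\dd Q .
\]
At fixed $a$ we have $\partial_tc=i\sqrt Ng(u)$, and so
\[
\partial_tG_w=2\sqrt N\re\la g(u),w+k'c^*\ra+Z_{\dot w}+\re\, i\iint(\partial_tk')c^*c^* .
\]
Subtracting gives the identity in \eqref{var}, with
\be\label{R}
R=-2\re X^*\dd X+N^{-1/2}\|w\|\times\text{tame}.
\ee
The singular terms cancel in $\dd X$:
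\begin{align*}
\dd B&=(\nabla_xk'-\dd\kappa)c^*-\kappa\bar k'c,\\
\dd D_{xy}&=\big(w(x)+(k'c^*)_x\big)c_y+\alpha(x)(k'c^*)_y+(x\leftrightarrow y).
\end{align*}
In the first line no derivative falls on $\omega$ in $\nabla_xk'-\dd\kappa$. In the second line the
contraction in $\dd(c_xc_y)$ has cancelled $\dd k$. Using $\int V_N=O(1/N)$ we obtain
\be\label{dX}
\|\dd X\,\Phi\|\le CN^{-1/2}\|w\|\big(\|(\cN+1)^{1/2}\Phi\|+N^{-1/2}\|\cN\Phi\|\big).
\ee
Together with \eqref{R}, this proves the bound on $R$. $\square$

\smallskip

We record four consequences.

{\it Displacements.} The commutator $i[G_w,X]$ differs from $\dd X$ by the terms
$\nabla w-\kappa\bar w+(\dd\kappa)c^*$ and $\sqrt{V_N/2}\,f_N\dd(\alpha\alpha)$. Here $\dd\kappa$ has
Hilbert-Schmidt norm $O(\|w\|)$ and operator norm $O(N^{-1/2}\|w\|)$. Hence
\be\label{comm}
\|[G_w,X]\Phi\|\le C\|w\|\,\|(1+\cN/N)\Phi\| ,
\ee
and the same holds for $Z_w$. Conjugation with $e^{iG_w}$ acts on $c$ by an affine Bogoliubov
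transformation. Integrating \eqref{comm}, we find for $\|w\|\le\sqrt N$
\be\label{shift}
\|e^{iG_w}\Phi\|_++\|e^{iZ_w}\Phi\|_+\le C\big(\|\Phi\|_++\|w\|\|\Phi\|\big).
\ee
Since $e^{iZ_w}$ just shifts $c$ by $w$, we also have for all $w$
\be\label{shift2}
\|\cD^{1/2}e^{iZ_w}\Phi\|\le C(1+\|w\|)^2\|\cD^{1/2}\Phi\| .
\ee

{\it Number cutoff.} Take $u=\ph$. Let $\vartheta$ be a smooth function of $\hat N/N$, equal to one
below $3/2$ and to zero above $2$. Then
\be\label{cut}
\|\cD^{1/2}\vartheta\Phi\|+\sqrt N\|(1-\vartheta)\Phi\|\le C\|\cD^{1/2}\Phi\| .
\ee
Indeed, moving $c$, $B$ or $D$ through $\vartheta$ shifts its argument, and leaves error terms of
size $O(\sqrt N)$ multiplied by differences of $\vartheta$ of size $O(1/N)$. Moreover
$\cN\ge N/C$ on vectors with $\hat N\ge3N/2$.

This gives examples of \eqref{data}. Apply $\exp(\frac12\iint kc^*c^*)$ to the coherent state
$\sqrt N\ph$ and normalize. The result is annihilated by $c-kc^*$, and all its moments of $\cN$ are
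bounded. On it, $D$ acts as $(kc^*)_x(kc^*)_y+\alpha(x)c_y+\alpha(y)c_x$, so $\la\cD\ra\le C$. After
applying $\vartheta$ and normalizing again we obtain \eqref{data}, with an asymptotically Gaussian
$\nu_N$.

{\it Short times.} The function $w=-iu$ solves the linearized equation, and
\be\label{ren}
\hat N-N\|u\|_2^2-\sqrt NG_{-iu}=\cN-2\re\iint kc^*c^* .
\ee
The right side lies between $\frac12\cN-C$ and $\frac32\cN+C$. By \eqref{var}, its time derivative
is $-\sqrt NR$. For $u=\ph$, the operator
\[
\cL=H-N\cE(\ph)=\cK+Q
\]
is conserved. Adding a large multiple of \eqref{ren} and a constant to $\cL$ gives a form equivalent
to $\cD$. Gronwall's lemma then shows that
\be\label{gron}
\|\cD^{1/2}e^{-itH}\Phi\|\le C\|\cD^{1/2}\Phi\|\qquad(\Phi\in\cF_{2N},\ |t|\le1).
\ee

Our initial state has $\la\cD\ra\le C$ by \eqref{data}. Hence $|\la\Psi,\cL\Psi_t\ra|\le C$ and
$|1-\la\Psi,e^{-it\cL}\Psi\ra|\le C|t|$ for $|t|\le1$. It follows that the spectral projection onto
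$|\cL|>N^\beta$ has expectation $O(N^{-\beta})$. We remove this part of $\Psi$, for a small
$\beta>0$ fixed below. This changes $\Psi_t$ and its marginals by $o(1)$, uniformly in $t$. From now
on,
\be\label{cons}
\Psi_t\in\cF_{2N},\qquad\|\cL\Psi_t\|\le N^\beta,\qquad\|(\hat N-N)\Psi_t\|\le C\sqrt N\qquad\text{for all }t .
\ee
The last bound holds initially because $\hat N-N=\cN+\sqrt NZ_{-i\ph}$. The measure $\nu_N$ always
refers to the original state.

{\it Reduction to finitely many modes.} Keldysh's theorem \cite{GK} states that a bounded
perturbation of a self-adjoint operator whose inverse lies in a Schatten class has discrete spectrum
and a complete system of generalized eigenvectors. It applies to $i$ times the complexification of
$J$.

Let $\cZ$ be the real span of the generalized eigenspaces of $J$ in a large disc around zero. This is
a finite dimensional symplectic space of smooth functions, and these spaces exhaust a dense subspace
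of $L^2$. Let $\Pi$ be the spectral projection onto $\cZ$. Define $\hat z=\Pi c$ by
$2\im\la w,\hat z\ra=Z_w$ for $w\in\cZ$. Given $\varepsilon>0$, we can choose $\cZ$ so that, for all
references $u$,
\be\label{low}
\cN\le\varepsilon\cD+C|\hat z|^2+C .
\ee

To see this, split $\cN$ into Fourier modes and write $c=(c-kc^*)+kc^*$. The gradient of $c-kc^*$ has
square at most $C\cD$. The high frequency part of $k$ has small Hilbert-Schmidt norm, uniformly in
$N$. So the high modes contribute at most $\varepsilon\cD/2$. Each of the finitely many remaining
modes is approximated in $L^2$ by elements of $\cZ$, and
$Z_v^2\le C\|v\|_2^2(\cN+1)$ controls the difference.

We take $\varepsilon$ small compared with the bound on $Q$. Then, for $u=\ph$,
\be\label{coer}
\cL\ge\tfrac12\cD-C|\hat z|^2-C .
\ee

In the same way, for large $\cZ$ the conserved form $\re\la v,g'(\ph)v\ra$ is equivalent to
$\|v\|_{H^1}^2$ on $\ker\Pi$. So $S(t)$ is bounded on $\ker\Pi$ in $H^1$, and also in $H^7$ because it
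commutes with $J^3$. All eigenvalues off the imaginary axis thus belong to $\cZ$. For $\lambda>0$ we
get $\|S(t)\|_{H^7\to H^7}\le C\sigma(t)$.

Since $\int_0^t\sigma(t-s)\sigma(s)^2ds\le C\sigma(t)^2$, Duhamel's formula and a continuity argument
(as in \cite{GS}) give
\be\label{cl}
\|u^\xi_t-\ph-N^{-1/2}S(t)\xi\|_{H^7}\le C\sigma(t)^2/N\qquad(|\xi|\le M,\ 0\le t\le T_N-K_0),
\ee
where $K_0$ and $C$ depend on $M$. For the remaining bounded time we use that the defocusing cubic
equation on the torus is globally well posed in $H^7$, with bounds uniform on bounded sets of data
and times \cite{Bo}. The smooth potential is a bounded perturbation in that proof. Thus
\be\label{cl2}
\|u_t^\xi-\ph\|_{H^7}\le C_{M,K'}\,e^{\lambda(t-T_N)}\qquad(|\xi|\le M,\ 0\le t\le T_N+K'+1).
\ee

\smallskip

{\it (ii) The linear regime.} In this part the reference function is $\ph$. For a linear map $\Gamma$
on $\cZ$ and a function $F$ on $\cZ$, we use the Weyl quantization
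\[
\Op_\Gamma F=\int\hat F(\theta)e^{i\theta\cdot\Gamma\hat z}d\theta .
\]
An \emph{$\eta$-cutoff} is a function $F=1-\cos\psi$, where $0\le\psi\le\pi/2$ is supported in a
fixed ball and $|\partial^j\psi|\le C_j\eta^{-j}$. Below, $p\geq1$ denotes exponents that depend only
on $\dim\cZ$.

Suppose that the commutators of the components of $\Gamma\hat z$ are bounded by $\hbar\le1$. By the
Weyl relations, $\Op_\Gamma$ is multiplicative on such cutoffs and their products, up to
$O(\eta^{-p}\hbar)$ in norm. Applied to $\cos^2\psi+\sin^2\psi=1$, this gives
$\|1-\Op_\Gamma F\|\le1+C\eta^{-p}\hbar$.

\smallskip

{\bf Lemma.} {\it Let $0\le\tau\le1$ and $L=\Gamma'S(\tau)\Gamma^{-1}$, with $\|L^{\pm1}\|\le C$.
Suppose that $\|\Gamma\|\le h\le C$, $\|\Gamma^{-1}\|\le m$ and $m^2\ge N^\beta$. If $F,F'$ are
$\eta$-cutoffs and $F'\circ L=1$ on the support of $F$, then
\be\label{step}
\|(1-\Op_{\Gamma'}F')\Psi_{t+\tau}\|\le(1+C\eta^{-p}\hbar)\|(1-\Op_\Gamma F)\Psi_t\|
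+C\eta^{-p}\Big(\hbar+\frac{hm^2}{\sqrt N}\Big)^{1/2}.
\ee
Moreover $\|\cD^{1/2}(\Op_\Gamma F)\Psi_t\|\le C\eta^{-p}m$.}

\smallskip

{\it Proof.} We first prove the last claim. Let $q=|\hat z|^2=\sum_az_a^2$ and
$\Phi=(1+q/m^2)^{-1}\Psi_t$. Then
\[
\re\la\Phi,\cL\Psi_t\ra=\la\Phi,\cL\Phi\ra
+m^{-2}\sum_a\Big(\la z_a\Phi,\cL z_a\Phi\ra-\tfrac12\la\Phi,[z_a,[\cL,z_a]]\Phi\ra\Big).
\]
The left side is at most $m^2$ by \eqref{cons}. The double commutator is a second derivative of $H$
under a shift of $a$, so it is bounded by $C(1+\cN/N)$. By \eqref{coer} and the canonical commutation
relations,
\[
\la z_a\Phi,\cL z_a\Phi\ra\ge-C\|(q+1)\Phi\|^2\ge-Cm^4 .
\]
A second use of \eqref{coer} gives $\la\Phi,\cD\Phi\ra\le Cm^2$.

The operators $z_a/m$ are bounded linear combinations of the components of $\Gamma\hat z$. Hence
$(\Op_\Gamma F)(1+q/m^2)=\Op_\Gamma\tilde F$, where $\tilde F$ has the same support as $F$ and similar
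derivative bounds. The claim now follows from \eqref{shift2}.

Next let $\Xi=\vartheta(\Op_\Gamma F)\Psi_t$ and $\Xi_s=e^{-isH}\Xi$. By \eqref{cut} and \eqref{gron},
\[
\|\Xi_s\|_+\le C\eta^{-p}m\quad(0\le s\le1),\qquad
\|\Xi-(\Op_\Gamma F)\Psi_t\|\le C\eta^{-p}m/\sqrt N .
\]
For $w\in\cZ$ and $G=G_{S(s)w}$, Theorem 2 gives
\[
\frac d{ds}\la\Xi_s,e^{iG}\Xi_s\ra=i\int_0^1\la e^{-iyG}\Xi_s,R\,e^{i(1-y)G}\Xi_s\ra\,dy .
\]
We estimate this with \eqref{var} and \eqref{shift}. The difference $e^{iG}-e^{iZ}$ has the same
form, with $Y$ in place of $R$ and $Z$ in one of the exponents. Therefore
\be\label{char}
\big|\la\Xi_\tau,e^{iZ_{S(\tau)w}}\Xi_\tau\ra-\la\Xi,e^{iZ_w}\Xi\ra\big|
\le C\eta^{-p}N^{-1/2}\|w\|(m^2+\|w\|^2).
\ee
For $\|w\|>\sqrt N$ this bound is trivial.

We integrate \eqref{char} against the Fourier transform of $(1-F')^2-1$, where
$\|w\|\le Ch|\theta|$. Note that $m/\sqrt N\le hm^2/\sqrt N$. Up to an error
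$C\eta^{-p}(\hbar+hm^2/\sqrt N)$, we find that $\|(1-\Op_{\Gamma'}F')\Xi_\tau\|^2$ equals the
expectation in $\Psi_t$ of
\[
\Op_\Gamma\big(F^2(1-F'\circ L)^2\big)=0 .
\]
Writing $\Psi_t=(1-\Op_\Gamma F)\Psi_t+(\Op_\Gamma F)\Psi_t$ gives \eqref{step}. $\square$

\smallskip

{\it Proof of Theorem 1(a).} Let $1\le T\le N^{\beta_0}$; shorter times are covered by \eqref{gron}.
Divide $[0,T]$ into $I=\lceil T\rceil$ equal steps with endpoints $t_i$, and put
$\Gamma_i=N^{-1/4}S(T-t_i)$. Then $L=1$ in every step. Since $S$ grows polynomially on $\cZ$, we can
take $h=CT^pN^{-1/4}$, $m=CT^pN^{1/4}$ and $\hbar=Ch^2$. We use $\beta=1/4$.

Choose $1/I$-cutoffs $F_i$, equal to one on the ball of radius $1+i/I$ and supported in the ball of
radius $1+(i+1)/I$. Initially $\|(1-\Op_{\Gamma_0}F_0)\Psi\|\le CT^pN^{-1/4}+o(1)$. For small $\beta_0$
the errors in \eqref{step} add up to $o(1)$. So $\Psi_T$ is within $o(1)$ of
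$\vartheta(\Op_{\Gamma_I}F_I)\Psi_T$, which has $\la\cN\ra=o(N)$. The number of particles orthogonal to
$\ph$ is at most $\cN$, and ${\rm Tr}\,\gamma^{(1)}_{N,T}\to1$. This proves (a). $\square$

\smallskip

From now on $\lambda>0$.

\smallskip

{\bf Theorem 3.} {\it Fix $M$, $K\geq1$ and $0<\eta<1$, and put $s=e^{-\lambda K}\sqrt N$. Let
$0\le T\le T_N-K$, and let $A\subset\cU$ be a closed subset of the ball of radius $M$. There is a
$C^{-1}\eta$-cutoff $F$, supported within distance $\eta$ of $A'=S(T)A/s$, such that
\[
\|(1-\Op_{1/s}F)\Psi_T\|\le\big(1-\nu_N(A)\big)^{1/2}+C\eta^{-p}e^{-\lambda K/2}+o(1).
\]
The constant $C$ does not depend on $K$ or $\eta$. The error $o(1)$ is uniform in $T$ and $A$.}

\smallskip

{\it Proof.} Write $\cZ=\cU\oplus\cU'$ with $\cU'$ invariant. Pick $\lambda'\in(\lambda/2,\lambda)$
larger than the real parts of the eigenvalues on $\cU'$. Use a Euclidean norm in which
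$\cU\perp\cU'$ and $\|S(t)|_{\cU'}\|\le e^{\lambda't}$ for $t\ge0$. With $t_i$ and $I$ as before, set
\[
\Gamma_i=s^{-1}\big(S(T-t_i)|_{\cU}\oplus e^{\lambda'(T-t_i)}\big).
\]
Each map $L$ is the identity on $\cU$ and a contraction on $\cU'$. It therefore does not increase the
distance to $A'$. In the Lemma we can take
\[
h_i=C\sigma(T-t_i)/s\le C,\qquad m_i=Cse^{-\lambda'(T-t_i)} .
\]
The components in $\cU$ commute with each other, so $\hbar\le Ce^{\lambda'T}/s$. Since
$e^{\lambda'T}\le N^{\lambda'/2\lambda}$, we can fix $\beta>0$ such that $\hbar\le N^{-\beta}$ and
$m_i^2\ge N^\beta$ for large $N$. Furthermore,
\[
h_im_i^2/\sqrt N\le Ce^{-\lambda K}(1+T-t_i)^re^{-(2\lambda'-\lambda)(T-t_i)} .
\]

Let $\eta_i=C^{-1}\eta(1+I-i)^{-2}$. Take an $\eta_i$-cutoff $F_i$ that equals one within distance
$\sum_{j<i}\eta_j$ of $A'$ and vanishes beyond distance $\sum_{j\le i}\eta_j$. The terms containing
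$\hbar$ in \eqref{step} add up to $o(1)$, because $I=O(\log N)$. The other terms add up to at most
$C\eta^{-p}e^{-\lambda K/2}$, because $2\lambda'>\lambda$.

At time zero we use the original state. By \eqref{data}, the $\cU'$-component of $\Gamma_0\hat z$ has
norm $O(N^{-\beta})$ on it. So, up to $o(1)$, $\Op_{\Gamma_0}F_0$ acts as the function
$F_0(S(T)\xi/s)$ of the commuting $\cU$-component $\xi$. This function equals one on $A$. The theorem
follows with $F=F_I$. $\square$

\smallskip

{\it (iii) The nonlinear regime.} Consider finitely many reference solutions $u^j$ of \eqref{GP},
possibly depending on $N$, such that $\cE(u^j)\to\cE(\ph)$ and $\|u^j\|_2\to1$. Consider also a finite
list $y$ of observables $Z_w/\sqrt N$ and $G_w/\sqrt N$, with $\|w\|\le C$, each built on one of these
references or on $\ph$.

On $\cF_{3N}$ these observables are bounded and have commutators $O(1/N)$. Their commutators with $X$
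are $O(N^{-1/2})$. This is \eqref{comm}, whose proof is unchanged if $X$ is built on another
reference. The explicit formulas for $\dd X$ show in the same way that their commutators with
$\sqrt N\dd X$ are $O(N^{-1/2})$.

Let $\cA$ be one of the forms
\[
1,\quad \hat N/N,\quad \cN/N,\quad \cK/N,\quad Q/N,\quad \cL/N,\quad Z_w/\sqrt N,\quad G_w/\sqrt N,\quad R/\sqrt N .
\]
By \eqref{R}, each $\cA$ is bounded, and commutes with $y$ up to $o(1)$, on bounded sequences in
$\cF_{3N}$ with $\la\cD\ra=O(N)$. For a polynomial $\pi$, the vectors $\pi(y)\Psi_t$ are of this kind,
by \eqref{exp} and \eqref{cons}.

Along a subsequence, $\la\Psi_t,\pi(y)\cA\Psi_t\ra$ converges for every $\pi$, independently of the
ordering of the factors. If $\cA\ge0$, the limit is nonnegative on squares and its moments grow at
most geometrically. It is therefore a positive measure with compact support. For $\cA=1$ we obtain a
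probability measure $\bP_t$, the limiting law of $y$. Testing with the vectors $\pi(y)\Psi_t$ shows
that inequalities between these forms become inequalities between the limiting measures. The limit of
a Weyl quantized function of $\hat z/\sqrt N$ is its integral against $\bP_t$, as one sees by
expanding the exponentials.

By \eqref{cons}, $\cL/N$ gives the zero measure and $\hat N/N$ gives $\bP_t$. It then follows from
\eqref{exp} that all the limiting measures have bounded densities with respect to $\bP_t$. For a given
reference $u$, let $e$ and $n$ be the densities of $\cK/N$ and $\cN/N$. We include among the variables
\[
z=\hat z/\sqrt N,\qquad z'=Z_{\dot u}/\sqrt N,\qquad
x'=G_{\dot u}/\sqrt N,\qquad x''=-G_{-iu}/\sqrt N,
\]
and the vector $x\in\cZ$ defined by $2\im\la w,x\ra=G_w/\sqrt N$ for $w\in\cZ$. From \eqref{exp},
\eqref{low}, \eqref{ren} and the bound on $Y_w$, we have almost surely
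\be\label{pt}
e+n\le C(|z|^2+|z'|),\qquad |x-z|+|x'-z'|\le Cn,\qquad n/2\le x''\le3n/2 .
\ee
In addition, every variable $Z_w/\sqrt N$ is bounded by $C\|w\|_2\sqrt n$.

Fix $\delta>0$, and a Euclidean norm on $\cZ$ for which $x\cdot Jx\le(\lambda+\delta)|x|^2$. We measure
the distance from $u$ by
\[
W=\big(|x|^4+x'^2+\epsilon^2x''^2\big)^{1/2},
\]
and write $W_j$ when $u=u^j$.

\smallskip

{\bf Theorem 4.} {\it There are $\epsilon,\rho_*,C>0$, depending on $\delta$ and $C_0$, with the
following property. Suppose $\|u^j_{T+t}-\ph\|_{H^7}\le d(t)$ for $0\le t\le\bar t$, where $d$ is
continuous and independent of $N$. Let
\[
\rho(t)=\rho_0\exp\int_0^t\big(2\lambda+4\delta+Cd(t')\big)dt' ,
\]
with $\rho_0>0$, and assume $\rho(\bar t)\le\rho_*$. Then, along any subsequence for which the two laws
exist,
\[
\bP_{T+\bar t}\big(\min_jW_j\le2\rho(\bar t)\big)\ge\bP_T\big(\min_jW_j\le\rho_0\big).
\]}

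{\it Proof.} By \eqref{pt},
\[
e+n\le CW+Cn^2,\qquad n\le2W/\epsilon .
\]
Hence $e+n\le CW$ on $\{W\le2\rho_*\}$ if $\rho_*$ is small compared with $\epsilon$. This constant $C$
does not depend on $\epsilon$.

We apply Theorem 2 with fixed $w\in\cZ$, with $w=\dot u$, and with $w=-iu$. The last two solve the
linearized equation along $u$. Also $\|\dot u\|\le Cd$, and $g'(u)-g'(\ph)=O(d)$. So the Heisenberg
derivatives of $x,x',x''$ have limiting densities $v,v',v''$ with
\[
|v-Jx|\le C(d\sqrt n+e+n),\qquad |v'|\le Cd\,(e+n),\qquad |v''|\le C(e+n).
\]
On $\{0<W\le2\rho_*\}$, the derivative of $W$ along this vector field is at most
\[
\big(2\lambda+2\delta+Cd+C\sqrt W+C\epsilon\big)W\le(2\lambda+4\delta+Cd)W ,
\]
if we choose first $\epsilon$ and then $\rho_*$ small.

Let $0\le\zeta\le1$ be smooth and nonincreasing, equal to one on $[0,1]$ and to zero on $[2,\infty)$.
Put
\[
F(t,y)=1-\prod_j\big(1-\zeta(W_j/\rho(t))\big).
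\]
The previous estimate shows that $\partial_tF$ plus the derivative of $F$ along the vector field is
almost surely nonnegative.

Approximate $F$ within $\epsilon'$ in $C^1$ by a polynomial $\pi(t,y)$, on a box containing all the
supports. The derivative of $\la\Psi_{T+t},\pi(t,y)\Psi_{T+t}\ra$ is bounded uniformly in $N$. For each
$t$, every limit point of this derivative is computed by the chain rule from a limiting law and its
densities, and so is at least $-C\epsilon'$. We integrate in $t$, use Fatou's lemma, and let
$\epsilon'\to0$. This gives $\int F(\bar t,y)\,d\bP_{T+\bar t}\ge\int F(0,y)\,d\bP_T$, which implies the
theorem. $\square$

\smallskip

{\it (iv) Proof of Theorem 1(b),(c).} By \eqref{data}, the measures $\nu_N$ have bounded second
moments. Fix $K'$, and fix $M$ so large that $\nu_N(|\xi|>M)$ is as small as we wish. By \eqref{cl2},
these choices determine $C_0$, and then $\ell$, $\cZ$ and the exponent $p$ of Theorem 3. For large $K$
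set
\[
\eta=e^{-\lambda K/4p},\qquad \delta=\lambda/32p .
\]
The constants below do not depend on $K$.

Let $t_N\le T_N+K'$ be any sequence of nonnegative times, and put $T=\min(t_N,T_N-K)$. We pass to
subsequences freely. In particular, $t_N-T$ converges to some $\bar t\le K+K'$. A time shift of size
$o(1)$ does not affect the limiting laws, since the time derivatives above are bounded.

Let $A=A_N$ be a closed subset of $\{|\xi|\le M\}$. Choose $\xi_j\in A$ such that the points
$S(T)\xi_j/s$ form an $\eta$-net of $A'$. Their number is bounded independently of $N$. We use
$u^j=u^{\xi_j}$ as references.

By Theorem 3 and \eqref{cl}, the following event has $\bP_T$-probability at least
$\lim\nu_N(A)-Ce^{-\lambda K/4}$: for some $j$, the variable $z$ built on $u^j$ satisfies
\[
|z|\le C\eta e^{-\lambda K}.
\]
By \eqref{cl}, $\dot u^j_T$ is the sum of a vector in $\cU$ of size $O(e^{-\lambda K})$ and a remainder
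of size $O(e^{-2\lambda K})$. Hence
\[
|z'|\le Ce^{-\lambda K}|z|+Ce^{-2\lambda K}\sqrt n .
\]
On the event above, \eqref{pt} therefore gives $e+n\le C\eta e^{-2\lambda K}$, and then
$W_j\le\rho_0:=C\eta e^{-2\lambda K}$.

We now apply Theorem 4 with $d(t)=Ce^{\lambda(t-K)}$, which is allowed by \eqref{cl2}. The integral of
$d$ is bounded independently of $K$, so
\[
\rho(\bar t)\le C\eta e^{4\delta K}=Ce^{-\lambda K/8p}.
\]
This is below $\rho_*$ for large $K$. Thus, at time $t_N$, with limiting probability at least
$\lim\nu_N(A)-Ce^{-\lambda K/4}$, one of the references has $n\le Ce^{-\lambda K/8p}$.

Fix a smooth function $w$. On this last event, the variable $a^*(w)a(w)/N$ is within
$Ce^{-\lambda K/16p}$ of $|\la w,u^j_{t_N}\ra|^2$. For $A$ we now take the sets
\[
\{|\xi|\le M:\ |\la w,u^\xi_{t_N}\ra|^2\le b\}\qquad\text{and}\qquad
\{|\xi|\le M:\ |\la w,u^\xi_{t_N}\ra|^2\ge b\},\qquad b\in\mathbb R .
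\]
Let $K\to\infty$ and then $M\to\infty$. We conclude that $a^*(w)a(w)/N$ has the same limiting law as
$|\la w,u^\xi_{t_N}\ra|^2$ under $\nu_N$.

Taking $k$-th moments, and using $\|u^\xi\|_2\to1$ for bounded $\xi$, shows that the difference in
\eqref{main} tends to zero when tested on $w^{\otimes k}$. By polarization it tends to zero weakly.
The averages over $\xi$ form a relatively compact set in trace norm, by \eqref{cl2} and the tightness
of $\nu_N$. Also ${\rm Tr}\,\gamma^{(k)}_{N,t}\to1$ by \eqref{cons}. For positive operators, weak
convergence together with convergence of the traces implies convergence in trace norm. Since $t_N$ was
arbitrary, (b) follows.

The first claim in (c) follows from (b) and \eqref{cl2}. For the second we use the uncertainty
principle. A normalized linear functional of $\xi$ corresponds to an operator $Z_w$. Its conjugate
$Z_{iw}$ has bounded second moment by \eqref{data}. In the spectral representation of $Z_w$, the
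initial state is therefore bounded in $H^1(\mathbb R)$, and the law of $Z_w$ has a bounded density.

Let $\xi,\xi'$ be independent with law $\nu_N$. We have $\|S(T_N)|_\cU\|\ge\sqrt N/C$. So there are
$M,c_0>0$ such that, with probability at least $1/2$,
\[
|\xi|,|\xi'|\le M,\qquad |S(T_N)(\xi-\xi')|\ge c_0\sqrt N .
\]
For such a pair, \eqref{cl} gives at time $T_N-K$
\[
u^\xi-u^{\xi'}=v+O(e^{-2\lambda K}),\qquad v\in\cU,\qquad |v|\ge c_0/(C\sigma(K)) .
\]
The vector $i\ph$ lies in $\ker J$, hence not in $\cU$. For a large fixed $K$, it follows that
$\inf_\theta\|u^\xi-e^{i\theta}u^{\xi'}\|_2$ is bounded below at that time.

The GP flow commutes with constant phases. Over bounded times it is bi-Lipschitz in $L^2$ on bounded
subsets of $H^7$. So a lower bound persists at time $T_N+\tau$. By (b),
\[
{\rm Tr}\big(\gamma^{(1)}_{N,T_N+\tau}\big)^2
=\iint{\rm Tr}\,P_{u^\xi}P_{u^{\xi'}}\,d\nu_N(\xi)\,d\nu_N(\xi')+o(1)
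\]
stays bounded away from one, and so does the largest eigenvalue. $\square$

\smallskip

{\it Conclusion.} The spectrum of the linearized GP equation decides the fate of a stationary
condensate. Without exponential growth, the condensate lasts for a power of $N$. With growth rate
$\lambda$, it fragments when $\sigma(t)$ reaches $\sqrt N$. The GP equation remains correct through
this event as an equation for a random field, with the same coupling constant $8\pi a_0$, and the
randomness is that of the unstable modes in the initial quantum state.

Our result has limits. It concerns Fock space states near a stationary solution on the torus. The
exponent $\beta_0$ in the stable case is not optimized. In the unstable case we reach $T_N+K'$ for every
fixed $K'$, but we do not know whether \eqref{main} holds up to $(1+\delta)T_N$. The corresponding
question for chaotic solutions of \eqref{GP} is also left open.

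\end{document}
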